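# Random restrictions of linear operators and matrices with independent columns

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to an absolute constant, the expected norm of an arbitrary random matrix $A$ with independent columns. This covers the restriction of any operator to a random set of coordinates. The formula is dimension-free and involves only the lengths of the columns and the distributions of the scalar variables $\|A^*x\|$. It rests on a union bound in which the sphere of $\ell_2^n$ counts as $n^C$ points. We also show that the probability that a random set is a set of isomorphism of an operator is governed by subsets of logarithmic size, even when this probability is exponentially small.

## 1. Introduction

### 1.1. Good subsets and random subsets

A selection theorem says that a large object has a well-behaved part. It is a different matter to decide when a part chosen by tossing coins will do. For operators on Hilbert space, the first problem is now much better understood than the second.

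Let $T$ be a norm-one operator on $\ell_2^n$. Following Vershynin [25], call $\sigma\subset\{1,\dots,n\}$ a *set of $\varepsilon$-isomorphism* if

$$(1-\varepsilon)\sum_{i\in\sigma}\|a_iTe_i\|^2\le\Big\|\sum_{i\in\sigma}a_iTe_i\Big\|^2\le(1+\varepsilon)\sum_{i\in\sigma}\|a_iTe_i\|^2 \tag{1}$$

for all scalars $a_i$. These sets form the *isomorphism structure* $\Sigma(T,\varepsilon)$. Extending the restricted invertibility principle of Bourgain and Tzafriri [4, 5], Vershynin found a probability measure on $\Sigma(T,\varepsilon)$ that selects each $i$ with probability at least $c\varepsilon^2\|Te_i\|^2$. The solution of the Kadison–Singer problem [16] later gave partitions into good sets, and it now has algorithmic proofs [8, 11].

The measure in [25] is a substitute for the product measure, which may give $\Sigma(T,\varepsilon)$ exponentially small mass; see also [10]. For the product measure, even the general estimate [19] of $\|TQ_\sigma\|$ carries a logarithmic factor, which is needed for some operators and not for others. Here $Q_\sigma$ is the coordinate projection.

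We find the correct order of this norm for every operator. The only property of $TQ_\sigma$ that we need is the independence of its columns.

### 1.2. The norm of a matrix with independent columns

Let $H$ be a finite-dimensional real or complex Hilbert space. Let $A:\ell_2^N\to H$ be a random operator whose columns $X_i=Ae_i$ are independent. They need not be centered or identically distributed. Put

$$R=\max_i\|X_i\|.$$

The letters $c,C,C_1,\dots$ stand for positive absolute constants.

There are two obvious lower bounds for $\|A\|$. One is $R$. The other is $\|A^*x\|$ for a fixed unit vector $x$, and

$$\|A^*x\|^2=\sum_i|\langle X_i,x\rangle|^2$$

is just a sum of independent nonnegative scalars. A net argument passes from one $x$ to all $x$ at a cost exponential in the dimension. Our main result says that, once $R$ is taken into account, the cost is polynomial.

**Theorem 1.1** (Polynomial union bound). *Let $\dim H\le n$, where $n\ge2$. There is a probability measure $\mu$ on the unit sphere of $H$ such that, for all $t>0$,*

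$$\mathbb P\{\|A\|>C(R+t)\}\le n^C\int\mathbb P\{\|A^*x\|>t\}\,d\mu(x). \tag{2}$$

The term $R$ is needed already for a single column that is uniform on the sphere. A power of $n$ is needed for $n$ columns drawn uniformly from $e_1,\dots,e_n$.

The dimension can be eliminated altogether by counting only the directions in which large values are likely.

**Definition 1.2.** The *weak norm* $w(A)$ is the supremum of the numbers $t>0$ with the following property: for some integer $m\ge1$ there are $m^3$ orthonormal vectors $x$, each satisfying

$$\mathbb P\{\|A^*x\|>t\}>\frac1{2m}.$$

If there is no such $t$, we set $w(A)=0$.

**Theorem 1.3.** *Every random matrix with independent columns satisfies*

$$c\,\big(\mathbb ER+w(A)\big)\le\mathbb E\|A\|\le C\,\big(\mathbb ER+w(A)\big). \tag{3}$$

For the columns $X_i=\mathbf 1_{\{i\in\sigma\}}Te_i/\|Te_i\|$, this gives the order of the upper Riesz bound of $(Te_i/\|Te_i\|)_{i\in\sigma}$ under any product measure.

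### 1.3. Consequences and earlier work

Rudelson's inequality [18] applies to arbitrary independent columns, but may overestimate $\|A\|$ by a factor $\sqrt{\log n}$. This factor has been removed under various further assumptions: log-concavity [1], regularity of marginals [21, 22], or summands that are small by a power of $\log n$ [6]. Two-sided formulas were known for i.i.d. entries [20] and for independent Gaussian entries [2, 15]. Several of these results give sharp constants or rates of convergence, which we do not recover. The point of (3) is that it is two-sided with no assumption besides independence of the columns.

Two forms of Theorem 1.1 are convenient in applications.

**Corollary 1.4.** *Let $\dim H\le n$, where $n\ge2$.*

*(a) For every $p\ge\max(1,\log n)$,*

$$\big(\mathbb E\|A\|^p\big)^{1/p}\le C\Big[(\mathbb ER^p)^{1/p}+\sup_{\|x\|=1}\big(\mathbb E\|A^*x\|^p\big)^{1/p}\Big].$$

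*(b) Let $0<\gamma\le1$. Suppose that $R\le t$ almost surely and that $\mathbb P\{\|A^*x\|>t\}\le n^{-\gamma}$ for every unit vector $x$. Then $\|A\|\le Ct/\sqrt\gamma$ with probability at least $1-1/n$.*

Part (a) follows by integrating (2) against $pt^{p-1}dt$, and the reverse inequality is trivial up to a constant. Part (b) follows from (2) and the scalar Lemma 3.1 below, used with $r=\lceil(C+1)/\gamma\rceil$.

Srivastava and Vershynin [21] asked for which distributions covariance estimation needs no logarithmic oversampling. Theorem 1.3 answers this as far as boundedness of the sample covariance matrix $AA^*/N$ is concerned. To see the criterion at work, take $N\ge n$ isotropic columns of length $O(\sqrt n)$ whose one-dimensional marginals have bounded moments of order $2+2\gamma$. By the von Bahr–Esseen inequality, (b) applies with $t=O(\sqrt N)$. Hence $\|A\|=O(\sqrt N)$, which is the norm bound in Tikhomirov's theorem [22].

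Next let $A=(a_{ij}\epsilon_{ij})$ be an $n\times n$ matrix with independent random signs, and let $p=\max(1,\log n)$. Apply the comparison of weak and strong moments [7] to the Rademacher sum $A^*x$ in (a). This gives

$$\mathbb E\|A\|\le C\Big[\max_i\|(a_{ij})_j\|+\max_j\|(a_{ij})_i\|+\sup_{\|x\|=\|y\|=1}\big(\mathbb E|\langle Ay,x\rangle|^p\big)^{1/p}\Big].$$

This inequality was conjectured by Latała and Świątkowski [14], and Latała [13] proved it up to a factor $\log\log\log n$. That special case is under active study, and we claim no priority for it.

### 1.4. The size of the isomorphism structure

We return to the two-sided estimate (1). The example in [25] of an exponentially small isomorphism structure has many pairs of equal columns. Our last theorem shows that obstructions of this local kind are the only ones.

Let $\Sigma_k(T,\varepsilon)$ be the family of sets all of whose subsets of cardinality at most $k$ belong to $\Sigma(T,\varepsilon)$.

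**Theorem 1.5.** *Let $T$ be a norm-one operator on $\ell_2^n$, let $0<\varepsilon<1/64$, and let $k\ge2$ be an integer. Let $\sigma$ contain each $i$ independently with probability $p_i\le\frac12\varepsilon^2\|Te_i\|^2$. Then*

$$\mathbb P\{\sigma\notin\Sigma(T,64\varepsilon)\mid\sigma\in\Sigma_k(T,\varepsilon)\}\le4^{-k}\|T\|_{\rm HS}^2.$$

Thus, as soon as $4^k\ge2\|T\|_{\rm HS}^2$,

$$\mathbb P\{\sigma\in\Sigma(T,\varepsilon)\}\le\mathbb P\{\sigma\in\Sigma_k(T,\varepsilon)\}\le2\,\mathbb P\{\sigma\in\Sigma(T,64\varepsilon)\},$$

however small these probabilities are. When there are no local obstructions, we obtain restricted invertibility on a truly random set of the full Bourgain–Tzafriri size.

**Corollary 1.6.** *Let $n\ge2$ and $0<\varepsilon<1/64$. Let $T$ be an operator on $\ell_2^n$ with $\|Te_i\|=1$ and $|\langle Te_i,Te_j\rangle|\le\varepsilon/\log_2n$ for $i\ne j$. Select each index independently with probability $\varepsilon^2/(2\|T\|^2)$. The result is a set of $64\varepsilon$-isomorphism with probability at least $1-1/n$.*

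Indeed, for $k=\lfloor\log_2n\rfloor+1$, Gershgorin's theorem shows that every set lies in $\Sigma_k(T/\|T\|,\varepsilon)$. The estimate in [24] has an extra factor $\log n$ in the denominator of the selection probability. The random paving theorems [5, 23] assume entries of order $(\log n)^{-1-\gamma}$.

## 2. Proof of Theorem 1.1

We look at a random part of the columns and use it to guess a direction $x$. If $\|A\|$ is much larger than $R$, then with probability at least $n^{-C}$ the *remaining* columns are large in that direction. Since they are independent of $x$, this will give (2).

For vectors $v_1,\dots,v_N\in H$, write

$$V_i=v_iv_i^*,\qquad S_I=\sum_{i\in I}V_i,\qquad S=\sum_{i=1}^NV_i,\qquad M_r=\max_{|I|\le r}\|S_I\|.$$

A *$\delta$-random set* $\tau$ contains each index independently with probability $\delta$. Its indicators are denoted by $\xi_i$.

We use the following form of the Kadison–Singer theorem.

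**Theorem 2.1** (Kyng–Luh–Song [12]). *For any finite family of vectors $v_i$ there are signs $\epsilon_i$ such that $\|\sum_i\epsilon_iV_i\|\le4\|\sum_iV_i^2\|^{1/2}$.*

We also need an estimate on polynomials of low degree.

**Lemma 2.2.** *Assume $\|S\|\le1$. Let $\tau$ be $\delta$-random, where $0<\delta<1$, and put $Z=S_\tau-\delta S$. If $f$ is an $H$-valued polynomial of degree less than $r$ in the $\xi_i$, then*

$$\|Zf\|_{L_2}\le2\sqrt{M_r}\,\|f\|_{L_2}.$$

*Proof.* Put $s=\sqrt{\delta(1-\delta)}\le1/2$ and $\chi_i=(\xi_i-\delta)/s$. The products $\chi_I=\prod_{i\in I}\chi_i$ are orthonormal, and

$$(\xi_i-\delta)\chi_i=s+(1-2\delta)\chi_i.$$

Write $f=\sum f_I\chi_I$ and $g=Zf=\sum g_I\chi_I$. Both sums involve only sets with $|I|\le r$. Then

$$\mathbb E\langle Zf,g\rangle=s\sum_I\sum_{i\notin I}\big(\langle V_if_I,g_{I\cup i}\rangle+\langle V_if_{I\cup i},g_I\rangle\big)+(1-2\delta)\sum_I\langle S_If_I,g_I\rangle.$$

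By the Cauchy–Schwarz inequality,

$$\sum_I\sum_{i\notin I}|\langle V_if_I,g_{I\cup i}\rangle|\le\Big(\sum_I\langle Sf_I,f_I\rangle\Big)^{1/2}\Big(\sum_J\langle S_Jg_J,g_J\rangle\Big)^{1/2}\le\sqrt{M_r}\,\|f\|_{L_2}\|g\|_{L_2}.$$

The same holds with $f$ and $g$ exchanged. So $\|g\|_{L_2}\le(\sqrt{M_r}+M_r)\|f\|_{L_2}$, and $M_r\le1$. ∎

**The guess.** Let $k=\lceil\log_2n\rceil$, and let $\ell$ be the least positive integer with $4^\ell\ge k$. Note that $\ell^2\le k$. Set

$$a=2^{-12},\qquad b=(a/32)^2,\qquad c_0=(b/64)^2,$$

$$\delta_1=\frac12,\qquad\delta_2=\frac a8,\qquad\delta_3=\frac{b^{2\ell+2}}{(\ell+1)^3}.$$

Choose $\delta$ uniformly from $\{\delta_1,\delta_2,\delta_3\}$, and then a $\delta$-random set $\tau$. If $S_\tau=0$, let $x$ be a fixed unit vector. Otherwise:

- If $\delta=\delta_1$, let $x$ be a measurably chosen unit eigenvector for the largest eigenvalue of $S_\tau$.
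- If $\delta\ne\delta_1$, choose $j\in\tau$ with probability $\|v_j\|^2/\operatorname{tr}S_\tau$ and let $x=S_\tau^\ell v_j/\|S_\tau^\ell v_j\|$.

This procedure reads only the vectors $(v_i)_{i\in\tau}$. We arrange that multiplying all vectors by a common positive number does not affect it.

**Proposition 2.3.** *Suppose $\|S\|=1$ and $\|v_i\|^2\le c_0$ for all $i$. Then, with probability at least $n^{-C_1}$,*

$$\langle S_{\tau^c}x,x\rangle\ge b/16. \tag{4}$$

*Proof.* At least one of the following holds:

1. $M_k\le4a$;
2. $M_k>4a$ and $M_{\ell+1}\le4b$;
3. $M_{\ell+1}>4b$.

In case 1, 2 or 3 we condition on $\delta=\delta_1$, $\delta_2$ or $\delta_3$ respectively. This costs a factor $1/3$.

*Case 1.* Let $Z=S_\tau-S/2$. Apply Lemma 2.2 repeatedly, $k$ times, to each vector of an orthonormal basis of $H$. We get

$$\mathbb E\|Z\|^{2k}\le\mathbb E\|Z^k\|_{\rm HS}^2\le n(4M_k)^k\le n2^{-8k}.$$

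So $\|Z\|\le1/8$ with probability at least $1-n4^{-k}\ge1/2$. On this event $\|S_\tau\|\ge3/8$, and

$$\langle S_{\tau^c}x,x\rangle=\|S_\tau\|-2\langle Zx,x\rangle\ge1/8.$$

*Cases 2 and 3.* Put $(r,\beta)=(k,a)$ in case 2 and $(r,\beta)=(\ell+1,b)$ in case 3. There is a set $I$ with $|I|\le r\le4^\ell$ and $\|S_I\|>4\beta$. Since $\sum_{i\in I}V_i^2\le c_0S$, Theorem 2.1 gives a partition $I=J\cup J'$ with

$$\|S_J-S_{J'}\|\le4\sqrt{c_0}=b/16. \tag{5}$$

We label the parts so that $\|S_J\|\ge2\beta$.

Condition on the event $\tau\cap I=J$, which has probability at least $\delta^r$. Then $S_\tau=S_J+W$, where $W=S_{\tau\setminus I}$ and $\tau\setminus I$ is a $\delta$-random subset of $I^c$. For $j\in J$ put $f_j=S_\tau^\ell v_j$, and let

$$D=\sum_{j\in J}\mathbb E\|f_j\|^2=\mathbb E\operatorname{tr}(S_JS_\tau^{2\ell}).$$

If $y$ is a top unit eigenvector of $S_J$, then $S_J\ge2\beta\,yy^*$. Also, by Jensen's inequality, $\langle S_\tau^{2\ell}y,y\rangle\ge\langle S_\tau y,y\rangle^{2\ell}\ge(2\beta)^{2\ell}$. Hence

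$$D\ge(2\beta)^{2\ell+1}. \tag{6}$$

For $s\ge0$ we have $s^{2\ell+1}\ge\beta s^{2\ell}-\beta^{2\ell+1}$. Moreover $\operatorname{tr}S_J\le rc_0\le4^\ell\beta$. With (6), this yields

$$\sum_{j\in J}\mathbb E\langle S_\tau f_j,f_j\rangle=\mathbb E\operatorname{tr}(S_JS_\tau^{2\ell+1})\ge\beta D-4^\ell\beta^{2\ell+2}\ge\frac{\beta D}2. \tag{7}$$

We claim that the contribution of $W$ is smaller:

$$\sum_{j\in J}\mathbb E\langle Wf_j,f_j\rangle\le\frac{\beta D}4. \tag{8}$$

In case 2, each $f_j$ is a polynomial of degree at most $\ell$ in $(\xi_i)_{i\notin I}$. Lemma 2.2, applied to $(v_i)_{i\notin I}$, bounds the left side of (8) by

$$\big(\delta_2+2\sqrt{M_{\ell+1}}\big)D\le\big(a/8+4\sqrt b\big)D=aD/4.$$

In case 3 we use the smallness of $\delta_3$. Since $0\le W\le\mathrm{Id}$, every fixed vector $u$ satisfies

$$\mathbb E\|Wu\|^2\le\mathbb E\|W^{1/2}u\|^2\le\delta_3\|u\|^2.$$

The identity

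$$f_j=S_J^\ell v_j+\sum_{q=0}^{\ell-1}S_\tau^{\ell-1-q}\,W\,S_J^qv_j$$

then gives $\|W^{1/2}f_j\|_{L_2}\le(\ell+1)\sqrt{\delta_3}$. As $|J|\le\ell+1$, the left side of (8) is at most $(\ell+1)^3\delta_3=b^{2\ell+2}$. By (6), this is at most $bD/4$. The claim is proved.

Subtracting (8) from (7), we obtain

$$\sum_{j\in J}\mathbb E\Big[\langle S_Jf_j,f_j\rangle-\frac\beta8\|f_j\|^2\Big]\ge\frac{\beta D}8.$$

Let $\mathcal E_j$ be the event that the $j$-th bracket is positive. That bracket never exceeds $\|v_j\|^2$, so

$$\sum_{j\in J}\|v_j\|^2\,\mathbb P(\mathcal E_j)\ge\beta D/8.$$

Since $\operatorname{tr}S_\tau\le n$, the procedure picks $j$ with probability at least $\|v_j\|^2/n$, whatever $\tau$ is. Therefore $\langle S_Jx,x\rangle>\beta/8$ with conditional probability at least $\beta D/(8n)$. In that event (5) gives

$$\langle S_{\tau^c}x,x\rangle\ge\langle S_{J'}x,x\rangle\ge\beta/8-b/16\ge b/16.$$

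Altogether, (4) holds with probability at least

$$\frac13\cdot\delta^r\cdot\frac{\beta(2\beta)^{2\ell+1}}{8n}.$$

Here $\delta^r$ equals $(a/8)^k$ in case 2 and is at least $e^{-C\ell^2}$ in case 3. Since $\ell^2\le k\le2\log_2n$, the whole expression is at least $n^{-C_1}$. ∎

*Proof of Theorem 1.1.* Run the procedure on $X_1,\dots,X_N$, using randomness independent of $A$. Let $\mu$ be the law of the output $x$. Consider the events

$$\mathcal B=\{\|A\|>C(R+t)\},\qquad\mathcal G=\Big\{\sum_{i\notin\tau}|\langle X_i,x\rangle|^2>t^2\Big\},$$

where $C\ge\max(C_1,c_0^{-1/2})$. On $\mathcal B$, the vectors $v_i=X_i/\|A\|$ satisfy the hypotheses of Proposition 2.3, and (4) implies $\mathcal G$. Thus

$$\mathbb P(\mathcal G)\ge n^{-C_1}\mathbb P(\mathcal B).$$

On the other hand, conditioning on $\tau$, $(X_i)_{i\in\tau}$ and $x$ does not change the law of $(X_i)_{i\notin\tau}$. For a fixed $x$, the sum over $i\notin\tau$ is at most the sum over all $i$. Hence

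$$\mathbb P(\mathcal G)\le\int\mathbb P\{\|A^*x\|>t\}\,d\mu(x).$$

These two estimates give (2). ∎

## 3. Proof of Theorem 1.3

We begin with a standard estimate of Hoffmann-Jørgensen type.

**Lemma 3.1.** *Let $Y$ be a finite sum of independent random variables with values in $[0,1]$. If $\mathbb P\{Y>1\}\le q$, then $\mathbb P\{Y>2r\}\le q^r$ for all integers $r\ge0$. In particular, $\mathbb EY\le4$ if $q\le1/2$.*

*Proof.* When the partial sums first exceed $1$, their value is at most $2$. Given the time at which this happens, the sum of the remaining terms is stochastically dominated by $Y$. So $\mathbb P\{Y>2r\}\le q\,\mathbb P\{Y>2r-2\}$ for $r\ge1$. ∎

We may assume $0<\mathbb ER<\infty$, since otherwise (3) is trivial. Write $A=A'+A''$, where $A'$ has columns $X_i'=X_i\mathbf 1_{\{\|X_i\|\le1\}}$. In both halves of the proof we shall normalize so that $\mathbb ER\le1/2$. Then $\mathbb P\{R\le1\}\ge1/2$. Considering the disjoint events on which $X_i$ is the only column of norm greater than $1$, we find

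$$\sum_i\mathbb E\|X_i''\|\le2\,\mathbb ER\le1. \tag{9}$$

Put $\Gamma=\mathbb EA'A'^*$.

*The lower bound.* Clearly $\mathbb ER\le\mathbb E\|A\|$. Normalize so that $\mathbb E\|A\|=1/2$. Markov's inequality and Lemma 3.1 give $\|\Gamma\|\le4$.

Let $t$, $m$ and $x_1,\dots,x_{m^3}$ be as in Definition 1.2. By Markov's inequality, $t\le m$. We show that $t\le100$.

Suppose instead that $m\ge t>100$. Let $\varphi(s)=\min\{(s-4)_+,1\}$ and

$$Y=\sum_l\varphi\big(\|A'^*x_l\|^2\big).$$

If $\|A^*x_l\|>t$, then either the $l$-th term equals $1$ or $\|A''^*x_l\|>1$. By (9),

$$\sum_l\mathbb P\{\|A''^*x_l\|>1\}\le\sum_l\mathbb E\|A''^*x_l\|\le m^{3/2}\,\mathbb E\|A''\|_{\rm HS}\le m^{3/2}.$$

So $\mathbb EY\ge m^2/2-m^{3/2}\ge m^2/4$.

Let $P$ be the orthogonal projection onto the span of the $x_l$. Deleting the $i$-th column changes $Y$ by at most $\|PX_i'\|^2$. The Efron–Stein inequality gives

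$$\operatorname{Var}Y\le\sum_i\mathbb E\|PX_i'\|^4\le\operatorname{tr}(P\Gamma)\le4m^3.$$

By Chebyshev's inequality, $\mathbb P\{Y=0\}\le64/m<3/4$. But $Y=0$ whenever $\|A\|\le2$, an event of probability at least $3/4$. This contradiction proves $w(A)\le200\,\mathbb E\|A\|$.

*The upper bound.* By homogeneity it suffices to show that $\mathbb E\|A\|\le C$ when $\mathbb ER\le1/2$ and $w(A)<1$. By (9), $\mathbb E\|A''\|\le1$. Also $w(A')\le w(A)$. So we may assume $A=A'$.

For each $m\ge1$, take a maximal orthonormal system of vectors $x$ with $\mathbb P\{\|A^*x\|>1\}>1/(2m)$, and let $E_m$ be its span. Then $\dim E_m<m^3$. By maximality and Lemma 3.1,

$$\mathbb P\{\|A^*x\|^2>2r\}\le(2m)^{-r}\qquad\text{for all unit }x\perp E_m. \tag{10}$$

Since $E_1=\{0\}$, we again have $\|\Gamma\|\le4$.

Let $d_0=2$ and $d_{j+1}=d_j^7$. We construct subspaces $\{0\}=F_0\subset F_1\subset\cdots$, with orthogonal projections $P_j$, such that

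$$E_{d_j/2}\subset F_j,\qquad\dim F_j\le d_j^3.$$

Say that a vector $v$ has *level* $j$ if $j$ is the least index with $\|P_jv\|^2>d_j^{-4}$. Given $F_0,\dots,F_j$, put

$$\Gamma_j=\sum_i\mathbb E\,X_iX_i^*\,\mathbf 1_{\{X_i\text{ has level }j\}}.$$

By Markov's inequality, $\operatorname{tr}\Gamma_j\le d_j^4\operatorname{tr}(P_j\Gamma)\le4d_j^7$. So $\Gamma_j$ has at most $4d_j^{16}$ eigenvalues greater than $d_j^{-9}$. Let $F_{j+1}$ be spanned by the corresponding eigenvectors, by $F_j$, by $E_{d_{j+1}/2}$, and by one vector outside $F_j$ if $F_j\ne H$. Then

$$\dim F_{j+1}\le4d_j^{16}+d_j^3+d_{j+1}^3/8+1\le d_{j+1}^3.$$

Eventually $F_j=H$, so every nonzero vector has a level $j\ge1$.

Split each column of level $j$ into three parts:

$$X_i^-=P_{j-1}X_i,\qquad X_i^0=(P_{j+1}-P_{j-1})X_i,\qquad X_i^+=(\mathrm{Id}-P_{j+1})X_i.$$

This gives $A=A^-+A^0+A^+$, and each of the three matrices has independent columns.

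*The middle part.* Put $\Pi_j=P_{j+1}-P_{j-1}$. Since $\sum_j\|\Pi_jx\|^2\le2\|x\|^2$, we have

$$\|A^0\|^2\le2\max_j\|\Pi_jA\|^2.$$

The range of $\Pi_j$ has dimension at most $d_{j+1}^3=d_{j-1}^{147}$ and is orthogonal to $E_{d_{j-1}/2}$. Theorem 1.1 and (10) give

$$\mathbb P\{\|\Pi_jA\|>C(1+\sqrt{2r})\}\le d_{j-1}^{\,147C-r}.$$

For $r\ge147C+1$, the sum of the right side over $j\ge1$ is at most $2\cdot2^{147C-r}$. Hence $\mathbb E\|A^0\|^2\le C_2$.

*The upper part.* The operator $\Gamma_j^+=(\mathrm{Id}-P_{j+1})\Gamma_j(\mathrm{Id}-P_{j+1})$ has norm at most $d_j^{-9}$ and trace at most $4d_j^7$. Thus $\|\Gamma_j^+\|_{\rm HS}\le2/d_j$. By independence,

$$\mathbb E\sum_{i\ne l}|\langle X_i^+,X_l^+\rangle|^2\le\Big\|\sum_{j\ge1}\Gamma_j^+\Big\|_{\rm HS}^2\le1.$$

The diagonal entries of the Gram matrix of $A^+$ are at most $1$. So $\mathbb E\|A^+\|^2\le2$.

*The lower part.* By the definition of level, $\|X_i^-\|^4\le\sum_{j\ge1}d_j^{-4}\|P_jX_i\|^2$. Put $\Gamma^-=\mathbb EA^-(A^-)^*$. Independence gives

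$$\mathbb E\|A^-(A^-)^*-\Gamma^-\|_{\rm HS}^2\le\sum_i\mathbb E\|X_i^-\|^4\le\sum_{j\ge1}\frac4{d_j}\le1.$$

Finally, $A^-=A-A^0-A^+$, so

$$\|\Gamma^-\|=\sup_{\|x\|=1}\mathbb E\|(A^-)^*x\|^2\le3(4+C_2+2).$$

Hence $\mathbb E\|A^-\|^2\le C_3$. The three estimates complete the proof. ∎

## 4. Proof of Theorem 1.5

Indices with $Te_i=0$ are never selected, so we discard them. Put

$$Ue_i=Te_i/\|Te_i\|,\qquad K=U^*U-\mathrm{Id},\qquad K_\sigma=Q_\sigma KQ_\sigma.$$

The matrix $K$ has zero diagonal, and $\sigma\in\Sigma(T,\varepsilon)$ exactly when $\|K_\sigma\|\le\varepsilon$. If $f$ and $g$ have disjoint supports, then $\langle Kf,g\rangle=\langle Uf,Ug\rangle$.

Call a random set $\rho$ *tame* if

$$\mathbb P\{\rho=I\cup\{i\}\}\le\varepsilon^2\|Te_i\|^2\,\mathbb P\{\rho=I\}\qquad\text{whenever }i\notin I.$$

The following facts are immediate from the definition.

- A tame set contains $i$ with probability at most $\varepsilon^2\|Te_i\|^2$.
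- If a tame set is split into two parts by fair coins, then each part is tame conditionally on the other.
- Our set $\sigma$, conditioned on $\sigma\in\Sigma_k(T,\varepsilon)$, is tame. This is because $\Sigma_k(T,\varepsilon)$ is closed under taking subsets and $p_i/(1-p_i)\le2p_i$.

**Lemma 4.1.** *Let $\rho$ be tame and let $z$ be a fixed vector. Put $g=Q_\rho z$ and $s=\mathbb E\|g\|^2$. Then*

$$\|U\mathbb Eg\|^2\le\varepsilon^2s,\qquad|\mathbb E\langle Kg,g\rangle|\le3\varepsilon s.$$

*Proof.* Let $q_i=\mathbb P\{i\in\rho\}$. Since $\|T\|=1$,

$$\|U\mathbb Eg\|^2\le\sum_i\frac{q_i^2|z_i|^2}{\|Te_i\|^2}\le\varepsilon^2\sum_iq_i|z_i|^2=\varepsilon^2s.$$

Now let $h=\mathbb E\langle Kg,g\rangle$. Split $\rho=\rho'\cup\rho''$ by fair coins, and write $g=g'+g''$ accordingly. As $K$ has zero diagonal,

$$\mathbb E\langle Ug',Ug''\rangle=\frac h4,\qquad\mathbb E\|Ug'\|^2=\frac s2+\frac h4.$$

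Apply the first estimate to $\rho''$ conditionally on $\rho'$, and use the Cauchy–Schwarz inequality. We get

$$\frac{h^2}{16}\le\Big(\frac s2+\frac h4\Big)\frac{\varepsilon^2s}2,$$

which implies $|h|\le3\varepsilon s$. ∎

*Proof of Theorem 1.5.* From now on $\sigma$ has the conditioned law. Split it as $\tau\cup\rho$ by independent signs $\epsilon_i$, with $\epsilon_i=1$ on $\tau$.

Let $\mathcal V$ be the linear space of random vectors $f=Q_\tau z(\tau)$, where each coordinate $z_i(\tau)$ is a polynomial of degree at most $k-1$ in the indicators $\mathbf 1_{\{l\in\tau\}}$, $l\ne i$. We claim that

$$|\mathbb E\langle K_\tau f,f\rangle|\le8\varepsilon\,\mathbb E\|f\|^2\qquad\text{for all }f\in\mathcal V. \tag{11}$$

Put $g=Q_\rho z(\tau)$ and $h=\mathbb E\langle Kf,f\rangle$. Given $\sigma$, the coordinate $z_i$ does not depend on $\epsilon_i$. Therefore $\mathbb E\|f\|^2=\mathbb E\|g\|^2$, and we call this number $s$.

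Given $\sigma$, the vector $f-g$ has coordinates $\epsilon_iz_i$, $i\in\sigma$. Its Walsh expansion involves only sets $I\subset\sigma$ with $|I|\le k$, and the coefficient at $I$ is a vector supported on $I$. For these sets $\|K_I\|\le\varepsilon$. By orthogonality,

$$|\mathbb E\langle K(f-g),f-g\rangle|\le\varepsilon\,\mathbb E\|f-g\|^2=2\varepsilon s.$$

Next we condition on $\tau$ and apply Lemma 4.1 to $\rho$. Since $\mathbb E\|Uf\|^2=s+h$, we obtain

$$|\mathbb E\langle Kg,g\rangle|\le3\varepsilon s,\qquad|\mathbb E\langle Kf,g\rangle|=|\mathbb E\langle Uf,Ug\rangle|\le\varepsilon\sqrt{s(s+h)}.$$

Together these give

$$|h|\le5\varepsilon s+2\varepsilon\sqrt{s(s+h)}\le7\varepsilon s+\varepsilon|h|,$$

and (11) follows.

Fix an index $l$. The vectors $f_r=K_\tau^rQ_\tau e_l$ belong to $\mathcal V$ for $0\le r\le k-1$. The form in (11) is Hermitian, so for $1\le r\le k-1$,

$$\|f_r\|_{L_2}^2=\mathbb E\langle K_\tau f_{r-1},f_r\rangle\le8\varepsilon\|f_{r-1}\|_{L_2}\|f_r\|_{L_2}.$$

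Iterating and summing over $l$, we get

$$\mathbb E\|K_\tau\|^{2k-2}\le(8\varepsilon)^{2k-2}\,\mathbb E|\tau|\le(8\varepsilon)^{2k-2}\varepsilon^2\|T\|_{\rm HS}^2.$$

Finally, $K_\sigma=4\,\mathbb E[K_\tau\mid\sigma]$ because $K$ has zero diagonal. By the inequalities of Jensen and Markov,

$$\mathbb P\{\|K_\sigma\|>64\varepsilon\}\le4^{1-k}\varepsilon^2\|T\|_{\rm HS}^2\le4^{-k}\|T\|_{\rm HS}^2.\qquad∎$$

**Remark 4.2.** Several ingredients are borrowed.

- Lemma 2.2 uses the standard decomposition into creation, annihilation and number operators [17], estimated as Haagerup and Pisier [9] did in the free case. Similar low-degree estimates have been used in recent work on random embeddings, and we claim no novelty for the lemma.
- Splitting by fair coins is the decoupling device of [4].
- The role of subsets of logarithmic size is familiar from random signings of graphs [3].
- The doubly exponential scales in Section 3 are modelled on [15].

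The main new step is Proposition 2.3. There the Kadison–Singer theorem is applied to a set of only about $\log n$ vectors, so a random choice hits the good partition with polynomial probability.

## References

[1] R. Adamczak, A. Litvak, A. Pajor, N. Tomczak-Jaegermann, Quantitative estimates of the convergence of the empirical covariance matrix in log-concave ensembles, *J. Amer. Math. Soc.* 23 (2010).

[2] A. Bandeira, R. van Handel, Sharp nonasymptotic bounds on the norm of random matrices with independent entries, *Ann. Probab.* 44 (2016).

[3] Y. Bilu, N. Linial, Lifts, discrepancy and nearly optimal spectral gap, *Combinatorica* 26 (2006).

[4] J. Bourgain, L. Tzafriri, Invertibility of "large" submatrices with applications to the geometry of Banach spaces and harmonic analysis, *Israel J. Math.* 57 (1987).

[5] J. Bourgain, L. Tzafriri, On a problem of Kadison and Singer, *J. Reine Angew. Math.* 420 (1991).

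[6] T. Brailovskaya, R. van Handel, Universality and sharp matrix concentration inequalities, *Geom. Funct. Anal.* 34 (2024).

[7] S. Dilworth, S. Montgomery-Smith, The distribution of vector-valued Rademacher series, *Ann. Probab.* 21 (1993).

[8] E. Ezeunala, H. Jiang, Kadison–Singer in deterministic polynomial time, arXiv:2609.17266.

[9] U. Haagerup, G. Pisier, Bounded linear operators between C\*-algebras, *Duke Math. J.* 71 (1993).

[10] H. Huang, M. Rudelson, K. Tikhomirov, Well-invertible column subsets of sparse matrices are rare, arXiv:2607.05384.

[11] T. Kathuria, A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison–Singer conjecture, arXiv:2609.18913.

[12] R. Kyng, K. Luh, Z. Song, Four deviations suffice for rank 1 matrices, *Adv. Math.* 375 (2020).

[13] R. Latała, On the spectral norm of Rademacher matrices, preprint (2024).

[14] R. Latała, W. Świątkowski, Norms of randomized circulant matrices, *Electron. J. Probab.* 27 (2022).

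[15] R. Latała, R. van Handel, P. Youssef, The dimension-free structure of nonhomogeneous random matrices, *Invent. Math.* 214 (2018).

[16] A. Marcus, D. Spielman, N. Srivastava, Interlacing families II: Mixed characteristic polynomials and the Kadison–Singer problem, *Ann. of Math.* 182 (2015).

[17] P.-A. Meyer, *Quantum Probability for Probabilists*, Lecture Notes in Math. 1538, Springer, 1993.

[18] M. Rudelson, Random vectors in the isotropic position, *J. Funct. Anal.* 164 (1999).

[19] M. Rudelson, R. Vershynin, Sampling from large matrices: an approach through geometric functional analysis, *J. ACM* 54 (2007).

[20] Y. Seginer, The expected norm of random matrices, *Combin. Probab. Comput.* 9 (2000).

[21] N. Srivastava, R. Vershynin, Covariance estimation for distributions with $2+\varepsilon$ moments, *Ann. Probab.* 41 (2013).

[22] K. Tikhomirov, Sample covariance matrices of heavy-tailed distributions, *Int. Math. Res. Not.* (2018).

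[23] J. Tropp, The random paving property for uniformly bounded matrices, *Studia Math.* 185 (2008).

[24] J. Tropp, Norms of random submatrices and sparse approximation, *C. R. Math. Acad. Sci. Paris* 346 (2008).

[25] R. Vershynin, Random sets of isomorphism of linear operators on Hilbert space, in *High Dimensional Probability*, IMS Lecture Notes Monogr. Ser. 51 (2006).
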